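\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Cls}{\mathscr{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
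\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Negative \(K\)-theory and traces]{Negative \(K\)-theory of operator-valued continuous functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Rosenberg's conjecture that the negative algebraic \(K\)-theory of C*-algebras is homotopy invariant: It fails in every degree \(\leq-3\) for a single separable AF algebra. In odd degrees it already fails for UHF algebras, the Jiang--Su algebra, and \(\mathrm{II}_1\) factors. The obstruction is a real-valued secondary invariant attached to a trace, which we construct from the Borel regulator and the Fuglede--Kadison determinant. The conjecture is known in degrees \(0\) and \(-1\), so only degree \(-2\) is left undecided.
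\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The group \(K_1(\CC)=\CC^\times\) has continuous parameters, whereas \(K_0\) of a Banach algebra has none. One expects the groups below \(K_0\) to be at least as rigid as \(K_0\). For commutative C*-algebras they are: For a compactum \(X\) and \({*}\leq0\), the group \(K_*(\Cls(X;F))\) is the connective topological \(K\)-theory of \(X\). This is due to Cortiñas--Thom~\cite{CT12} for \(F=\CC\), after Friedlander--Walker~\cite{FW}, and to Aoki~\cite[Theorem~A]{Aoki1} for \(F=\RR\) and \(\mathbf{H}\). The expected extension to arbitrary coefficients is \cite[Conjecture~2.2]{Ros97}:

\begin{conjecture}[Rosenberg]\label{ros}
Let \(A\) be a real or complex C*-algebra. For \({*}\leq0\), the inclusion of constant functions induces an isomorphism \(K_*(A)\to K_*(\Cls([0,1];A))\).
\end{conjecture}

Besides the commutative case, this is known for stable algebras \cite{Kar79,SW} and for properly infinite ones \cite{CP}. For general \(A\), it is classical in degree \(0\), and Aoki~\cite{Aoki3} proved it in degree \(-1\), even for Banach rings. We show that it is false.

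\begin{Theorem}\label{main}
There is a unital separable complex AF algebra \(A\) such that \(K_*(A)\to K_*(\Cls([0,1];A))\) is not surjective for any \({*}\leq-3\).
\end{Theorem}

The map is split injective with cokernel \(K_*(CA)\), where \(CA=\Cls_0((0,1];A)\) is the cone. We write \(\cZ\) for the Jiang--Su algebra. The precise result is the following:

\begin{Theorem}\label{cones}
The group \(K_*(CA)\) admits a surjection onto \(\Cls_0((0,1];\RR)\) in each of the following cases:
\begin{enumerate}
\item The degree \({*}\leq-3\) is odd, and \(A\) is a unital C*-algebra that has a tracial state and contains \(\cZ\) unitally.
\item The degree \({*}\leq-4\) is even, and \(A\) is the \(c_0\)-sum \(\bigoplus_{l\geq1}M_{2^l}(\CC)\).
\end{enumerate}
\end{Theorem}

These classes are detected by traces. We write \(\Theta(A)\) for the cofiber of the comparison map \(K(A)\to K^\tp(A)\).

\begin{Theorem}\label{trace}
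Let \(n\geq2\) be even. To every C*-algebra \(A\) and every positive trace \(\tau\) on \(A\) of norm \(\leq1\), one can attach a homomorphism \(\rho_\tau\colon\Theta_{-n}(A)\to\RR\) with the following properties:
\begin{enumerate}
\item We have \(\rho_\tau\circ\varphi_*=\rho_{\tau\circ\varphi}\) for every \(*\)-homomorphism \(\varphi\colon A'\to A\).
\item The composite \(K_0(A)\simeq K^\tp_{-n}(A)\to\Theta_{-n}(A)\to\RR\) is the map induced by \(\tau\).
\item For each \(w\in\Theta_{-n}(A)\), the function \(\tau\mapsto\rho_\tau(w)\) is weak-\(*\) continuous.
\end{enumerate}
In particular, every bounded trace vanishes on the image of \(K_{-n}(A)\to K^\tp_{-n}(A)\simeq K_0(A)\).
\end{Theorem}

We add some comments on the scope of these statements.

\begin{remark}
Theorem~\ref{cones}\,(1) covers infinite-dimensional UHF algebras, which absorb \(\cZ\) by \cite{JS}. It therefore covers \(\mathrm{II}_1\) factors as well. Among unital exact C*-algebras containing \(\cZ\) unitally, a tracial state is the only obstruction to Conjecture~\ref{ros}; see Corollary~\ref{dichotomy}.
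\end{remark}

\begin{remark}
The CAR algebra \(M_{2^\infty}\) is an inductive limit of matrix algebras, all of which have vanishing negative \(K\)-theory. Yet \(K_{-3}(M_{2^\infty})\) surjects onto \(\RR/\ZZ[1/2]\); see Corollary~\ref{large}. This surjection is an analog in negative degrees of the de la Harpe--Skandalis determinant~\cite{HS}.
\end{remark}

\begin{remark}
The discreteness conjecture proposed in \cite{Aoki2} implies Conjecture~\ref{ros}, so it is false as well.
\end{remark}

\subsection{Methods}

A class of degree \(-n\) has no determinant, but its product with a class of degree \(n+1\) does. We multiply by a class \(\xi\in K_{n+1}(\CC[\SL_m(\CC)])\) with nonzero Borel regulator. For each representation \(V\) of \(\SL_m(\CC)\), we then get a normalized Fuglede--Kadison determinant, whose logarithm we call \(\Delta(V)\). Since \(\xi\) is primitive, \(\Delta\) takes tensor products to sums, so it is linear in \(k\) along the tensor powers of the standard representation. On the other hand, a matrix of fixed size contributes only \(O(\sqrt k)\), because the weights of the \(k\)th tensor power typically have size \(\sqrt k\). The slope \(\lim_k\Delta/k\) thus ignores everything of finite rank. This slope is \(\rho_\tau\).

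To produce classes, we exploit the fact that the rank of a Hilbert module over \(\cZ\) can vary continuously, while the trace of a projection in \(\cZ\) cannot.

Several ingredients are borrowed. Our regulator is a real version of the multiplicative character of Connes--Karoubi~\cite{CK}, written with the forms of Kamber--Tondeur and Bismut--Lott~\cite{BL}. The growth of the Borel class under symmetric powers (see \cite{BBI}) suggested the use of large representations. The passage to the limit is Tate's construction of canonical heights. That multiplier algebras of UHF-type algebras contain projections with a continuum of traces goes back to Elliott~\cite{Ell}.

\subsection{What is left}

We do not decide Conjecture~\ref{ros} in degree \(-2\), which is now the only undecided degree. Our invariant first appears on \(\Theta_{-2}(CA)\simeq K_{-3}(CA)\) and says nothing about \(K_{-2}(CA)\). Any proof in that degree has to use the C*-structure, since homotopy invariance for Banach algebras holds exactly in degrees \(0\) and \(-1\) among the nonpositive ones; see Proposition~\ref{banach}.

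\subsection*{Organization}

Section~\ref{s:comp} recalls the comparison theorems that we use. Section~\ref{s:det} shows that one universal determinant is nontrivial. We construct \(\rho_\tau\) in Section~\ref{s:rho} and the counterexamples in Section~\ref{s:ex}.

\subsection*{Conventions}

Algebras are complex and need not be unital. We write \(R^+\) for the unitization and \(K(R)\) for the fiber of the map \(K(R^+)\to K(\CC)\) of nonconnective \(K\)-theory spectra. We write \(\cK\) and \(\cL^1\) for the compact and the trace-class operators on \(\ell^2\), and \(e_{ik}\) for the matrix units, where \(i,k\geq1\). We fix an even integer \(n=2j\geq2\) throughout.

\section{Comparison with topological \texorpdfstring{\(K\)}{K}-theory}\label{s:comp}

The comparison map \(K(A)\to K^\tp(A)\) is natural in the Banach algebra \(A\) and compatible with products; see \cite{Ros05} for a survey. We need three results about it.

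\begin{theorem}[Karoubi~\cite{Kar79}, Suslin--Wodzicki~\cite{SW}]\label{sw}
The functor \(K\) takes short exact sequences of C*-algebras to fiber sequences. The map \(K(\cK)\to K^\tp(\cK)\) is an equivalence.
\end{theorem}

Hence \(\Theta\) also takes short exact sequences of C*-algebras to fiber sequences, and \(\Theta(\cK)=0\). Since \(K^\tp(CA)=0\), we have
\begin{equation}\label{e:cone}
\Theta_*(CA)\simeq K_{*-1}(CA).
\end{equation}

\begin{theorem}[Friedlander--Walker~\cite{FW}; see also {\cite[Theorem~A]{Aoki1}}]\label{fw}
If \(A\) is a matrix algebra over \(\CC\), then \(K_*(CA)=0\) for \({*}\leq0\).
\end{theorem}

For a Banach algebra \(A\), let \(\cL A\) be the projective tensor product \(A\mathbin{\widehat\otimes}\cL^1\). The corner embedding \(a\mapsto a\otimes e_{11}\) induces an equivalence \(K^\tp(A)\simeq K^\tp(\cL A)\).

\begin{theorem}[Cortiñas--Thom {\cite[Theorem~6.2.1]{CT08}}]\label{ct}
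The map \(K_*(\cL A)\to K^\tp_*(\cL A)\) is an isomorphism for \({*}\leq0\).
\end{theorem}

By the five lemma, we get a natural isomorphism
\begin{equation}\label{e:theta}
\Theta_{-n}(A)\simeq\pi_{-n}\cofib(K(A)\to K(\cL A)).
\end{equation}
Let \(b\in K_{-n}(\cL^1)\simeq K^\tp_{-n}(\CC)\simeq\ZZ\) be the Bott generator. For a projection \(p\) over \(A\), the product \([p]\cdot b\in K_{-n}(\cL A)\) corresponds to \([p]\in K_0(A)\simeq K^\tp_{-n}(A)\).

\section{A nontrivial determinant}\label{s:det}

Let \(G=\SL_m(\CC)\), regarded as a discrete group, and let \(S\) be its standard representation. Let \(\delta,\iota_1,\iota_2\colon G\to G\times G\) be the diagonal and the two inclusions. We write \(\det\colon K_1(\cL^1)\to\CC^\times\) for the Fredholm determinant. The purpose of this section is to prove the following:

\begin{proposition}\label{xi}
For \(m\) large, there is a class \(\xi\in K_{n+1}(\CC[G])\) such that
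\begin{enumerate}
\item \(\delta_*\xi=\iota_{1*}\xi+\iota_{2*}\xi\) in \(K_{n+1}(\CC[G\times G])\), and
\item the class \(y=S_*\xi\in K_{n+1}(\CC)\) satisfies \(\lvert\det(b\cdot y)\rvert\neq1\).
\end{enumerate}
\end{proposition}

\subsection{Assembly and the Borel class}

For a unital ring \(R\), let \(\cM(R)\) be the groupoid of finitely generated projective modules. A local system \(\cV\colon Y\to\cM(R)\) on a space \(Y\) induces the assembly map
\[
\alpha_\cV\colon\pi^{\mathrm s}_*(Y_+)\to\pi^{\mathrm s}_*(\cM(R)_+)\to K_*(R),
\]
which is compatible with external products. We identify stable homotopy with framed bordism.

Consider a flat complex vector bundle with a hermitian metric on a manifold. Write its connection as \(\nabla^h+\omega\), where \(\nabla^h\) is unitary and \(\omega\) is self-adjoint. Flatness means that \(\nabla^h\omega=0\) and that \(\nabla^h\) has curvature \(-\omega^2\). The real closed form \(i^j\tr\omega^{2j+1}\) represents a nonzero multiple of the Borel class in \(H^{n+1}(B\SL(\CC);\RR)\); see \cite[Section~I]{BL}.

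\begin{theorem}[Borel~\cite{Bor}]\label{borel}
This class is nonzero on the Hurewicz image of \(K_{n+1}(\CC)=\pi_{n+1}(B\SL(\CC)^+)\).
\end{theorem}

\subsection{A regulator}

Let \(\cB=(\cL^1)^+\). We extend the trace to \(\cB\) by \(\Tr(1)=0\), and accordingly let \(\det\) be trivial on scalar matrices. Let \(\TT^n\) be the \(n\)-torus and \(\cA=\Cls^\infty(\TT^n;\cB)\).

A local system \(\cV\colon Y\to\cM(\cA)\) on a manifold gives a smooth bundle of finitely generated projective \(\cB\)-modules on \(Y\times\TT^n\), with a flat partial connection along \(Y\). Choose a connection \(\nabla\) extending this partial connection. Choose also a \(\cB\)-valued hermitian metric and a connection \(\nabla^h\) preserving it. Such metrics exist and form a convex set, since \(\cB\) is closed under holomorphic functional calculus in \(\cK^+\). Let \(F_s\) be the curvature of \((1-s)\nabla^h+s\nabla\). The Chern--Simons form
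\[
\cs=\frac1{n!}\int_0^1\Tr\bigl((\nabla-\nabla^h)F_s^n\bigr)\,ds
\quad\text{satisfies}\quad
d\cs=\frac{\Tr F_1^{n+1}-\Tr F_0^{n+1}}{(n+1)!}.
\]

\begin{lemma}\label{reg}
There is a homomorphism \(\reg\colon K_{n+1}(\cA)\to\RR\) such that
\[
\reg(\alpha_\cV[Y])=\operatorname{Re}\int_{Y\times\TT^n}\cs
\]
for every closed framed \((n+1)\)-manifold \(Y\) and every \(\cV\).
\end{lemma}

\begin{proof}
Over a manifold \(Y\) of any dimension, the form \(\operatorname{Re}\cs\) is closed. Indeed, \(F_1\) vanishes on pairs of vectors tangent to \(Y\), so \(F_1^{n+1}=0\) because \(\dim\TT^n=n\). Moreover, \(F_0\) is skew-adjoint and \(n+1\) is odd, so \(\Tr F_0^{n+1}\) is purely imaginary.

All choices extend over a bordism. By Stokes's theorem, the integral is therefore independent of the choices and bordism invariant. It defines a real-valued linear map on \(\pi^{\mathrm s}_{n+1}(\cM(\cA)_+)\otimes\QQ=H_{n+1}(\cM(\cA);\QQ)\).

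The integral is additive under direct sums of local systems. Hence this map kills \(I^2\), where \(I\) is the augmentation ideal of the Pontryagin ring \(H_*(\cM(\cA);\QQ)\). By the group completion theorem and the Milnor--Moore theorem, assembly identifies the degree \(n+1\) part of \(I/I^2\) with \(K_{n+1}(\cA)\otimes\QQ\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{xi}]
Take a map \(S^{n+1}\to B\SL(\CC)^+\) on which the Borel class is nonzero. The plus construction does not change stable homotopy, so we get a class \(\eta\in\pi^{\mathrm s}_{n+1}(B\SL(\CC))\). The diagonal of \(S^{n+1}\) is homotopic to the sum of the two inclusions, so \(\delta_*\eta=\iota_{1*}\eta+\iota_{2*}\eta\). For \(m\) large, both \(\eta\) and this relation are defined over \(G\). Let \(\xi\in K_{n+1}(\CC[G])\) be the assembly of \(\eta\). Then (1) holds. Also, \(y=\alpha_V[Y]\) for a closed framed manifold \(Y\) with a flat bundle \(V\) such that
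\[
\beta=\int_Yi^j\tr\omega^{2j+1}\neq0.
\]

We prove (2). Let \(t_1,\dots,t_n\) be the coordinates on \(\TT^n\) and let \(u\in\GL_k(\cB)\) represent \(b\cdot y\). Put \(x=b\cdot\{t_1,\dots,t_n\}\in K_0(\cB[t_1^{\pm1},\dots,t_n^{\pm1}])\). Then
\begin{equation}\label{e:assoc}
x\cdot y=\pm[u]\cdot\{t_1,\dots,t_n\}\quad\text{in }K_{n+1}(\cA).
\end{equation}
We apply \(\reg\) to both sides.

For the left-hand side, consider a finitely generated projective \(\cA\)-module \(P\), regarded as a bundle on \(\TT^n\). Equip it with a hermitian connection of curvature \(F_P\). The class \([P]\cdot y\) is the assembly of \(P\otimes V\) on \(Y\). For the tensor product connections, we have \(\nabla-\nabla^h=\omega\) and \(F_s=F_P+(s^2-1)\omega^2\). Hence
\[
\int_{Y\times\TT^n}\cs
=\frac{\int_0^1(s^2-1)^j\,ds}{j!}\cdot\int_{\TT^n}\frac{\Tr F_P^j}{j!}\cdot\int_Y\tr\omega^{2j+1}.
\]
The middle factor is \((-2\pi i)^j\) times the top Chern number of \(P\) computed with \(\Tr\). The image of \(x\) in \(K_0(\Cls(\TT^n;\cL^1))\simeq\mathrm{KU}^0(\TT^n)\) is the product of the Bott generator with the classes of the \(n\) coordinates, so its top Chern number is \(\pm1\). Therefore, \(\reg(x\cdot y)\) is a nonzero real multiple of \(\beta\).

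Up to sign and torsion, the right-hand side of \eqref{e:assoc} is the assembly of the local system on \(S^1\times\TT^n\) with holonomies \(u,t_1,\dots,t_n\). The associated bundle on \(S^1\times\TT^n\times\TT^n\) is \(U\boxtimes L\). Here \(U\) is the flat \(\cB\)-bundle on \(S^1\) with holonomy \(u\), and \(L\) is the Poincaré line bundle. The standard unitary connection on \(L\) extends its partial flat connection, and its curvature satisfies \(\int F_L^n/n!=\pm(2\pi)^n\). Let \(\omega_U\) be the self-adjoint part of the connection of \(U\) for some metric. Then \(\cs=\Tr(\omega_U)\wedge F_L^n/n!\). As unitary holonomy has a determinant of modulus one, \(\int_{S^1}\Tr\omega_U=\pm\log\lvert\det u\rvert\). So \(\reg\) of the right-hand side is \(\pm(2\pi)^n\log\lvert\det u\rvert\), and this must be nonzero.
\end{proof}

\section{Traces in negative degrees}\label{s:rho}

In this section, we prove Theorem~\ref{trace}. We fix \(G\) and \(\xi\) as in Proposition~\ref{xi}.

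\subsection{The length of a representation}

A \emph{representation} of \(G\) means a nonzero finite-dimensional algebraic representation with an \(\mathrm{SU}(m)\)-invariant inner product. Let \((X_a)_a\) be an orthonormal basis of the traceless hermitian matrices. The Casimir operator \(\Omega_V=\sum_aV(X_a)^2\) is positive, and it is a scalar when \(V\) is irreducible.

\begin{definition}
The \emph{length} of \(V\) is \(\ell(V)=1+\tr_V(\Omega_V^{1/2})\), where \(\tr_V\) is the normalized trace on \(\End V\).
\end{definition}

Thus \(\ell(V)\) is the average of the lengths of the irreducible summands, weighted by dimension. For an irreducible representation \(V\boxtimes V'\) of \(G\times G\), we put \(\ell(V\boxtimes V')=\ell(V)+\ell(V')\).

\begin{lemma}\label{length}
The following hold:
\begin{enumerate}
\item For each \(g\in G\), there is a constant \(c\) with \(\norm{V(g)}\leq e^{c\ell(V)}\) for all irreducible \(V\).
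\item If \(V\) and \(V'\) are irreducible, each irreducible summand of \(V\otimes V'\) has length at most \(2(\ell(V)+\ell(V'))\).
\item We have \(\ell(S^{\otimes k})=O(\sqrt k)\).
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write \(g\) as an element of \(\mathrm{SU}(m)\) times \(\exp X\) with \(X\) traceless hermitian, and use \(V(X)^2\leq\norm X_2^2\,\Omega_V\). For (2), use \(\Omega_{V\otimes V'}\leq2(\Omega_V\otimes1+1\otimes\Omega_{V'})\). For (3), note that each \(X_a\) is traceless, so the normalized trace of \(\Omega_{S^{\otimes k}}\) is \(k\tr_S\Omega_S\). Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Determinants modulo finite rank}

Let \(\cN\) be a von Neumann algebra with a faithful normal semifinite trace \(\Tr\), and let \(\cJ\subset\cN\) be the ideal of trace-class elements. The \emph{rank} \(\rk X\) is the trace of the support projection of \(X\). It is subadditive, invariant under adjoints, and does not increase under multiplication. For invertible \(U\in1+\cJ\), put
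\[
D(U)=\Tr\log\lvert U\rvert.
\]
This is the logarithm of the semifinite Fuglede--Kadison determinant. It satisfies \(D(UU')=D(U)+D(U')\) and is invariant under conjugation by invertible elements of \(\cN\); see \cite{Bro,HKS}.

\begin{definition}
An \emph{\((L,r)\)-regularization} of \(X\in1+\cJ\) is an invertible element \(U\in1+\cJ\) with \(\norm{U^{\pm1}}\leq e^L\) and \(\rk(U-X)\leq r\).
\end{definition}

\begin{lemma}\label{pert}
Let \(X\in1+\cJ\) and \(L>0\).
\begin{enumerate}
\item Two \((L,r)\)-regularizations \(U\) and \(U'\) of \(X\) satisfy \(\lvert D(U)-D(U')\rvert\leq8Lr\).
\item Suppose that \(\norm X,\norm Y\leq e^L\) and \(\rk(YX-1)\leq r\) for some \(Y\in\cN\). Then \(X\) has an \((L,r)\)-regularization \(U\) with \(D(U)=\Tr\log\max(\lvert X\rvert,e^{-L})\).
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), put \(Z=U'U^{-1}\). Then \(\rk(Z-1)\leq2r\), so \(\log\lvert Z\rvert\) has rank at most \(4r\). Its norm is at most \(2L\).

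For (2), let \(q\) be the spectral projection of \(\lvert X\rvert\) for \([0,e^{-L})\). A vector \(\zeta\) in the kernel of \(YX-1\) satisfies \(\norm{X\zeta}\geq e^{-L}\norm\zeta\). So this kernel meets the range of \(q\) trivially, and \(\Tr q\leq r\).

We can write \(X=X_0(1+X_1)\) with \(X_0\) invertible and \(X_1\in e\cN e\) for a projection \(e\) of finite trace. Since \(e\cN e\) is finite, the kernel projections of \(X\) and \(X^*\) are equivalent. Hence \(X=W\lvert X\rvert\) for a unitary \(W\in\cN\). The element \(U=W\max(\lvert X\rvert,e^{-L})\) satisfies \(U-X=(U-X)q\), so it is the desired regularization.
\end{proof}

Now let \(A\) be a unital C*-algebra. Let \(\mathcal FA\subset\cL A\) be the algebraic ideal generated by \(1\otimes e_{11}\), and put \(Q=\cL A/\mathcal FA\). Let \(H\) be \(G\) or \(G\times G\). We write \(K_1(Q[H])\) for the kernel of the split surjection \(K_1(Q^+[H])\to K_1(\CC[H])\). By the usual description of relative \(K_1\), it is the group of invertible matrices over \(Q^+[H]\) that are congruent to \(1\) modulo \(Q[H]\), made abelian and divided by conjugation by \(\GL(\CC[H])\).

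Take \(z\in K_1(Q[H])\). Lift a representing matrix and its inverse to \(u,v\in1+M_k(\cL A[H])\). For a tracial state \(\tau\) on \(A\) and a representation \(V\) of \(H\), consider
\[
\cN=\pi_\tau(A)''\mathbin{\overline\otimes}B(\ell^2)\otimes M_k(\CC)\otimes\End V.
\]
We give it the product of \(\tau\), the usual traces on \(B(\ell^2)\) and \(M_k(\CC)\), and the \emph{normalized} trace \(\tr_V\). Applying \(V\) to the group elements gives \(V(u),V(v)\in1+\cJ\).

The entries of \(vu-1\) are finite sums of terms \(x(1\otimes e_{11})x'\otimes g\), and each such term has rank at most \(1\) in \(\cN\). Together with Lemma~\ref{length}\,(1), this gives a constant \(c>0\) such that
\[
\norm{V(u)},\norm{V(v)}\leq e^{c\ell(V)},\qquad\rk(V(v)V(u)-1)\leq c
\]
for all \(\tau\) and all irreducible \(V\). For irreducible \(V\), we define
\begin{equation}\label{e:delta}
\Delta_\tau(z,V)=\Tr\log\max\bigl(\lvert V(u)\rvert,e^{-c\ell(V)}\bigr).
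\end{equation}
For general \(V\), we average over the irreducible summands, weighted by dimension. This depends on the choices of \(u\) and \(c\). In what follows, constants implied by \(O(\cdot)\) may depend on \(z\) and on such choices, but never on \(\tau\) or on the representations.

\begin{lemma}\label{delta}
The following hold:
\begin{enumerate}
\item Up to \(O(\ell(V))\), the number \(\Delta_\tau(z,V)\) is independent of the choices and additive in \(z\).
\item If \(z\in K_1(Q[G])\) satisfies \(\delta_*z=\iota_{1*}z+\iota_{2*}z\), then
\[
\Delta_\tau(z,V\otimes V')=\Delta_\tau(z,V)+\Delta_\tau(z,V')+O(\ell(V)+\ell(V')).
\]
\item For fixed choices and fixed \(V\), the function \(\tau\mapsto\Delta_\tau(z,V)\) is weak-\(*\) continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
By averaging, we may assume that \(V\) and \(V'\) are irreducible. By Lemma~\ref{pert}, we have \(\Delta_\tau(z,V)=D(U)+O(\ell(V))\) for \emph{any} \((O(\ell(V)),O(1))\)-regularization \(U\) of \(V(u)\).

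For (1), another lift of the same matrix changes \(V(u)\) by an operator of rank \(O(1)\), so \(U\) is still such a regularization. Stabilization changes nothing. A product of such regularizations is such a regularization of the product. For \(Z\in\GL_k(\CC[H])\), the conjugate \(V(Z)UV(Z)^{-1}\) is such a regularization of \(V(ZuZ^{-1})\). The claim now follows from the two properties of \(D\).

For (2), apply (1) to the representation \(V\boxtimes V'\) of \(G\times G\). The class \(\iota_{1*}z\) gives the operator \(V(u)\otimes1\), so it contributes \(\Delta_\tau(z,V)\) up to the allowed error. Likewise, \(\iota_{2*}z\) contributes \(\Delta_\tau(z,V')\). The class \(\delta_*z\) gives \((V\otimes V')(u)\). We regularize this on each irreducible summand of \(V\otimes V'\) as in Lemma~\ref{pert}\,(2). By Lemma~\ref{length}\,(2), the result is an \((O(\ell(V)+\ell(V')),O(1))\)-regularization, and its value under \(D\) is \(\Delta_\tau(z,V\otimes V')\).

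For (3), put \(X=V(u)\). The operator in \eqref{e:delta} is \((X^*X-1)f(X^*X)\) for a continuous function \(f\) independent of \(\tau\). The first factor is a matrix over \(\cL A\), and the second is a matrix over the C*-algebra \((A\otimes\cK)^+\). For \(x\in\cL A\) and \(x'\in(A\otimes\cK)^+\), the number \((\tau\otimes\Tr)(xx')\) is bounded by \(\norm x_{\cL A}\norm{x'}\). It is continuous in \(\tau\) when \(x\) is a finite matrix over \(A\). By density, it is always continuous in \(\tau\).
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{trace}]
We first treat unital algebras, unital homomorphisms, and tracial states. The composite \(A\to\cL A\to Q\) is zero, so \eqref{e:theta} gives a natural map \(\Theta_{-n}(A)\to K_{-n}(Q)\). For \(w\in\Theta_{-n}(A)\), let \(z\in K_1(Q[G])\) be the product of its image with \(\xi\). By Proposition~\ref{xi}\,(1), we have \(\delta_*z=\iota_{1*}z+\iota_{2*}z\). Put
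\[
a_k(\tau)=2^{-k}\Delta_\tau(z,S^{\otimes2^k}).
\]
By Lemmas~\ref{delta}\,(2) and~\ref{length}\,(3), we have \(a_{k+1}(\tau)-a_k(\tau)=O(2^{-k/2})\). So \(a_k(\tau)\) converges uniformly in \(\tau\) to a limit \(\lambda_\tau(w)\). By Lemmas~\ref{delta}\,(1) and~\ref{length}\,(3), the limit is independent of the choices and additive in \(w\). It is continuous in \(\tau\) by Lemma~\ref{delta}\,(3), and it is natural in \((A,\tau)\) by \eqref{e:delta}.

It remains to normalize. Let \(u_0\in1+M_k(\cL^1[G])\) be an invertible matrix representing \(b\cdot\xi\in K_1(\cL^1[G])\), and put
\[
d(V)=\frac{\log\lvert\det V(u_0)\rvert}{\dim V}.
\]
Proposition~\ref{xi} gives \(d(V\otimes V')=d(V)+d(V')\) and \(d(S)\neq0\). Suppose that \(w\) is the image of \([p]\in K_0(A)\) for a projection \(p\) over \(A\). Then \(z\) is the image of \([p]\cdot b\cdot\xi\), so we can take \(u=1+p\otimes(u_0-1)\). This matrix is invertible over \((\cL A)^+[G]\), so \(V(u)\) is its own regularization. Therefore,
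\[
\Delta_\tau(z,V)=\tau(p)d(V)+O(\ell(V)),
\]
and \(\lambda_\tau(w)=\tau(p)d(S)\). Thus \(\lambda_\tau/d(S)\) has the required properties.

In general, a positive trace \(\tau\) of norm \(\leq1\) on \(A\) extends uniquely to a tracial state \(\tau^+\) on \(A^+\). This extension is natural and weak-\(*\) continuous. We define \(\rho_\tau\) to be the composite of \(\Theta_{-n}(A)\to\Theta_{-n}(A^+)\) with \(\lambda_{\tau^+}/d(S)\). The last assertion of the theorem follows from (2), since \(K_{-n}(A)\to K^\tp_{-n}(A)\to\Theta_{-n}(A)\) is zero.
\end{proof}

\section{Counterexamples}\label{s:ex}

Let \(A\) be a C*-algebra with a tracial state \(\tau\). By \eqref{e:cone} and Theorem~\ref{trace}, we have a homomorphism
\begin{equation}\label{e:rho}
\rho\colon K_{-n-1}(CA)\simeq\Theta_{-n}(CA)\to\Cls_0((0,1];\RR),
\qquad\rho(w)(t)=\rho_{\tau\circ\ev_t}(w).
\end{equation}
The function \(\rho(w)\) is continuous on \([0,1]\) by property (3). It vanishes at \(0\) by property (1), since \(\ev_0\) factors through the zero algebra.

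\subsection{Odd degrees}

Theorem~\ref{cones}\,(1) follows from the next statement.

\begin{theorem}\label{odd}
If \(A\) is unital and contains \(\cZ\) unitally, then \eqref{e:rho} is surjective.
\end{theorem}

We first construct a universal class. Put \(\epsilon_i=2^{-i}/100\) for \(i\geq2\). Let \(E\subset\Cls([0,1];\cK)\) be the C*-subalgebra of those \(f\) such that, for each \(i\geq2\), the \(i\)th row and column of \(f(s)\) vanish for \(s\geq\epsilon_i\). The image of \(\ev_0\) is closed and contains all matrix units, so we have an extension
\[
0\to J\to E\xrightarrow{\ev_0}\cK\to0.
\]
Let \(p\in E\) be the constant function \(e_{11}\). By Theorem~\ref{sw}, the map \(\Theta(J)\to\Theta(E)\) is an equivalence. Let \(w_0\in\Theta_{-n}(J)\) correspond to the image of \([p]\in K_0(E)\).

\begin{lemma}\label{universal}
Every positive trace \(\sigma\) on \(J\) of norm \(\leq1\) satisfies \(\rho_\sigma(w_0)=\lim_{k\to\infty}\sigma(s^{1/k}e_{11})\), where \(s\) is the coordinate on \([0,1]\).
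\end{lemma}

\begin{proof}
Let \(\bar\sigma\) be the canonical extension of \(\sigma\) to \(E\), which is a trace of the same norm. Theorem~\ref{trace} gives \(\rho_\sigma(w_0)=\bar\sigma(p)\). This is the norm of the restriction of \(\sigma\) to \(pJp=\Cls_0((0,1])e_{11}\), which is the stated limit.
\end{proof}

The unique tracial state \(\tau\) of \(\cZ\) has a dimension function \(d_\tau(x)=\lim_k\tau(x^{1/k})\). We use the following from \cite[Theorem~2.1 and Corollary~4.6]{Ror}:

\begin{theorem}[Rørdam]\label{rordam}
There is a positive contraction \(a\in\cZ\) with \(\tau(f(a))=\int_0^1f\) for all \(f\in\Cls([0,1])\). If positive elements \(x,x'\in\cZ\) satisfy \(d_\tau(x)<d_\tau(x')\), then \(x\) is Cuntz subequivalent to \(x'\). In particular, \((x-1/2)_+=y^*y\) for some \(y\in\overline{x'\cZ}\).
\end{theorem}

\begin{lemma}\label{windows}
There are elements \(v_i\in\cZ\) for \(i\geq2\) with the following properties, where \(f\) and \(f'\) denote continuous functions on \([0,1]\):
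\begin{enumerate}
\item We have \(v_i^*v_k=0\) for \(i\neq k\), and \(f(a)v_i=0\) whenever \(f\) vanishes on \([0,1/2]\).
\item If \(f\) and \(f'\) vanish outside a common open interval of length \(\epsilon_i\), then \(f(a)v_i^*v_if'(a)=(ff')(a)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Choose pairwise disjoint open intervals \(I_{i,c}\subset(0,1/2)\) of length \(5\epsilon_i\), for \(i\geq2\) and \(c\in\ZZ/3\). Let \(x_{i,c}\) be a function of \(a\) that is positive exactly on \(I_{i,c}\) and zero elsewhere.

Fix \(i\) and write \(\epsilon=\epsilon_i\). For \(l\in\ZZ\), choose continuous functions \(\psi_l,\chi_l\colon\RR\to[0,1]\) as follows. The function \(\psi_l\) vanishes outside \(((l-1)\epsilon,(l+1)\epsilon)\), and \(\sum_l\psi_l^2=1\). The function \(\chi_l\) is \(1\) on that interval and vanishes outside \(((l-2)\epsilon,(l+2)\epsilon)\).

Since \(d_\tau(\chi_l(a))\leq4\epsilon<d_\tau(x_{i,c})\), we can write \((\chi_l(a)-1/2)_+=y_l^*y_l\) with \(y_l\in\overline{x_{i,c}\cZ}\), where \(c\) is the residue of \(l\). Put \(r_l=\sqrt2\,y_l\psi_l(a)\) and \(v_i=\sum_lr_l\), which is a finite sum.

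Property (1) holds because the intervals \(I_{i,c}\) are disjoint and lie in \((0,1/2)\). For (2), we have \(r_l^*r_l=\psi_l(a)^2\), and \(r_l^*r_{l'}=0\) unless \(l\equiv l'\) modulo \(3\). If \(\lvert l-l'\rvert\geq3\), an open interval of length \(\epsilon\) cannot meet both \(\{\psi_l\neq0\}\) and \(\{\psi_{l'}\neq0\}\). In that case \(f(a)r_l^*r_{l'}f'(a)=0\). So only the diagonal terms survive, and they add up to \((ff')(a)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
By naturality, we may assume \(A=\cZ\). The continuous functions \(g\colon[0,1]\to[0,1/2]\) with \(g(0)=0\) generate the target as a group, so it suffices to realize such a function. Define \(h\in C\cZ\) by
\[
h(t)=(a-1+g(t))_+.
\]
Put \(v_1=1\). For \(f=(f_{ik})\in J\cap\Cls([0,1];M_N(\CC))\), define
\[
\varphi(f)=\sum_{i,k}v_if_{ik}(h)v_k^*\in C\cZ.
\]
Each \(f_{ik}(h(t))\) is a function of \(a\) that vanishes on \([0,1/2]\). If \(i\geq2\) or \(k\geq2\), it moreover vanishes outside the interval \((1-g(t),1-g(t)+\epsilon_i)\) or \((1-g(t),1-g(t)+\epsilon_k)\), respectively. By Lemma~\ref{windows}, the product
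\[
f_{ik}(h)\,v_k^*v_{k'}\,f'_{k'i'}(h)
\]
is therefore \((f_{ik}f'_{ki'})(h)\) for \(k=k'\) and zero otherwise. Hence \(\varphi\) is a \(*\)-homomorphism on each of the C*-algebras \(J\cap\Cls([0,1];M_N(\CC))\). Their union is dense in \(J\), so we obtain \(\varphi\colon J\to C\cZ\). By Lemma~\ref{universal},
\[
\rho(\varphi_*w_0)(t)=\rho_{\tau\circ\ev_t\circ\varphi}(w_0)=\lim_{k\to\infty}\tau(h(t)^{1/k})=g(t).\qedhere
\]
\end{proof}

\begin{corollary}\label{large}
In the situation of Theorem~\ref{odd}, the group \(K_{-n-1}(A)\) surjects onto \(\RR/\tau(K_0(A))\).
\end{corollary}

\begin{proof}
Evaluating at \(t=1\) shows that \(\rho_\tau\colon\Theta_{-n}(A)\to\RR\) is surjective. Hence the cokernel of \(K_0(A)\to\Theta_{-n}(A)\) surjects onto \(\RR/\tau(K_0(A))\). This cokernel is a subgroup of \(K_{-n-1}(A)\), and the surjection extends since its target is divisible.
\end{proof}

\begin{corollary}\label{dichotomy}
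Let \(A\) be a unital exact C*-algebra containing \(\cZ\) unitally. Then Conjecture~\ref{ros} holds for \(A\) if and only if \(A\) has no tracial state.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{odd}. Suppose that \(A\) has no tracial state. By Haagerup's theorem~\cite{Haa}, it has no normalized quasitrace, so some \(M_k(A)\) is properly infinite by \cite{BH}. Then so is \(\Cls([0,1];M_k(A))\). For properly infinite C*-algebras, algebraic and topological \(K\)-theory agree by \cite{CP}, and the latter is homotopy invariant.
\end{proof}

\subsection{Even degrees}

The classes just constructed are invisible to matrix algebras. By continuity in the trace, they cannot be lifted along a finite-dimensional approximation, and the obstruction lies one degree lower.

\begin{proof}[Proof of Theorem~\ref{cones}\,(2)]
Let \(B\) be the CAR algebra with its tracial state \(\tau\). It is the closure of the increasing union of the subalgebras \(B_l\simeq M_{2^l}(\CC)\). Let \(B'\subset\prod_lB_l\) be the C*-algebra of sequences that converge in \(B\), and let \(I\) be the \(c_0\)-sum of the \(B_l\). Taking the limit gives an extension \(0\to I\to B'\to B\to0\). Passing to cones, we get an exact sequence
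\[
\Theta_{-n}(CB')\to\Theta_{-n}(CB)\xrightarrow{\partial}\Theta_{-n-1}(CI)\simeq K_{-n-2}(CI).
\]

We claim that the surjection \(\rho\) of Theorem~\ref{odd} vanishes on the image of \(\Theta_{-n}(CB')\). Fix \(w\in\Theta_{-n}(CB')\) and \(t\in[0,1]\). Consider the traces \(\sigma_l(f)=\tau(f(t)_l)\) on \(CB'\). Each \(\sigma_l\) factors through \(CB_l\), and \(\Theta_{-n}(CB_l)=0\) by Theorem~\ref{fw} and \eqref{e:cone}. Hence \(\rho_{\sigma_l}(w)=0\). The \(\sigma_l\) converge weak-\(*\) to the pullback of \(\tau\circ\ev_t\) along \(CB'\to CB\), so the claim follows from Theorem~\ref{trace}.

Thus \(\rho\) induces a surjection from the image of \(\partial\) onto \(\Cls_0((0,1];\RR)\). As this group is divisible, the surjection extends to \(K_{-n-2}(CI)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
With the notation above, take \(A=B\times I^+\). By Theorem~\ref{sw}, both \(K_*(CB)\) and \(K_*(CI)\) are direct summands of \(K_*(CA)\). By Theorem~\ref{cones}, the first is nonzero for odd \({*}\leq-3\) and the second for even \({*}\leq-4\).
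\end{proof}

\subsection{Variant: Banach algebras}

We finish by showing that the range in Aoki's theorem on Banach rings is optimal. This is a small variation on \cite[Section~7]{Aoki3}, from which we take the idea of comparing with a formal completion.

\begin{proposition}\label{banach}
For each \(d\geq2\), there is a commutative unital Banach algebra \(A\) such that \(K_{-d}(A)\to K_{-d}(\Cls([0,1];A))\) is not surjective.
\end{proposition}

\begin{proof}
Let \(R=\bigoplus_kR_k\) be the homogeneous coordinate ring of the Fermat hypersurface \(Y\subset\mathbf P^{d+1}\) of degree \(d+3\). By \cite[Theorem~2.1]{CHWW}, we have \(K_{-d}(R)\simeq\bigoplus_{k\geq1}H^d(Y,\mathcal O(k))\). This is nonzero because \(\mathcal O(1)\) is the canonical bundle of \(Y\).

Put \(\widehat R=\prod_kR_k\). The punctured spectra of \(R\) and \(\widehat R\) are regular and noetherian, so they have no negative \(K\)-theory. As \(d\geq2\), localization and excision~\cite{TT} show that \(K_{-d}(R)\to K_{-d}(\widehat R)\) is an isomorphism.

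Give \(R_k\) the quotient of the \(\ell^1\)-norm on coefficients, and let \(A\) be the \(\ell^1\)-sum of the \(R_k\). Since \(R\subset A\subset\widehat R\), we have \(K_{-d}(A)\neq0\). However, \(\sum_kf_k\mapsto\sum_kt^kf_k\) is a homotopy from an endomorphism factoring through \(\CC\) to the identity of \(A\). If the map in the statement were surjective, both would induce the same map on \(K_{-d}(A)\), which would then vanish.
\end{proof}

\end{document}
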